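\documentclass[reqno,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\OK}{\mathcal{O}}
\newcommand{\OA}{\mathcal{O}_{\mathbf{A}}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\kk}{\Bbbk}
\newcommand{\x}{\bm{x}}
\newcommand{\y}{\bm{y}}
\newcommand{\z}{\bm{z}}
\newcommand{\m}{\bm{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cha}{char}
\DeclareMathOperator{\dv}{div}
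\DeclareMathOperator{\supp}{supp}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Sums of three cubes without the Ratios Conjecture]{Optimal sums of three cubes in $\mathbb{F}_q[t]$\\ without the Ratios Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11D45 (11D25, 11P05, 11T55, 14F20, 14G05)}

\begin{document}

\begin{abstract}
Let $\FF_q$ be a fixed, sufficiently large finite field of characteristic at least $5$. We prove unconditionally that almost every $k\in\FF_q[t]$ is a sum of three cubes of polynomials whose degrees barely exceed $\frac13\deg k$. This was previously known under the Ratios Conjecture. The main step is an asymptotic formula, with a power saving, for the Fermat cubic in six variables.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\OK=\FF_q[t]$. If $x^3+y^3+z^3=k$ in $\OK$, then one of $x,y,z$ has degree at least $\frac13\deg k$. To measure how nearly this can be attained, put
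\[
S_A=\left\{k\in\OK:\ k=x^3+y^3+z^3\text{ for some }x,y,z\in\OK\text{ of degree}\le\tfrac13\deg k+A\right\}.
\]
Thus $S_{2/3}$ is the set of strict sums of three cubes, for which the degrees are at most $\lceil\frac13\deg k\rceil$.

Suppose that $\cha(\FF_q)>3$. Following work of Wang \cite{Wang} over $\mathbb Z$, Browning, Glas and Wang \cite{BGW1} deduced from a case of the Ratios Conjecture that $S_{2/3}$ has positive lower density. Assuming a second case as well, they showed in \cite[Theorem~1.1]{BGW2} that the lower density of $S_A$ tends to $1$ as $A\to\infty$; their argument gives $1-O_q(A^{-1/3})$. Unconditionally, a mean value estimate of Glas and Hochfilzer \cite{GH} produces $\gg_{q,\eps} q^{(1-\eps)B}$ strict sums of degree at most $B$. As far as we know, no $S_A$ has been shown to have positive density without a hypothesis. Our main result removes both hypotheses for large $q$ and improves the rate.

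\begin{theorem}\label{THM:main}
There are absolute constants $q_0,\delta_0>0$ with the following property. Suppose $q\ge q_0$ and $\cha(\FF_q)>3$. Then for every $A\ge\frac23$ the lower density of $S_A$ is at least
\[
1-\frac{300}{q^2A}.
\]
More precisely, once $B$ is large enough in terms of $q$, at least this proportion of the polynomials of degree $B$ lie in $S_A$, for all $\frac23\le A\le\delta_0B$.
\end{theorem}

Here $q$ is fixed, and it may be prime. It follows that if $A(B)\to\infty$ arbitrarily slowly, then a density $1$ of $k\in\OK$ lie in $S_{A(\deg k)}$. No bounded function would do, since each $S_A$ has upper density less than $1$ by \cite[Theorem~1.2]{BGW2}.

The theorem falls short of the natural goal in two respects. The constant $q_0$ is effective but very large, and for $q<q_0$ we do not improve on the conditional result of \cite{BGW2}. Moreover, the rate $1/A$ is what the second moment gives, and we do not claim that it is the true one.

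Theorem~\ref{THM:main} rests on a counting result for $F(\x)=x_1^3+\dots+x_6^3$. Let $\cP_X$ be the space of polynomials of degree at most $X$. Let $\Upsilon$ be the set of linear spaces obtained by splitting the six variables into three pairs and imposing on each pair an equation $x_i+\zeta x_j=0$, with $\zeta\in\FF_q$ and $\zeta^3=1$. Weights, and the product of local densities $\mu(W)$, are defined in \S~\ref{SEC:local}.

\begin{theorem}\label{THM:count}
There are absolute constants $q_0>0$ and $\delta\in(0,1)$ with the following property. Suppose $q\ge q_0$ and $\cha(\FF_q)>3$. If $W$ is a weight of level $D$, with $\deg D\le\delta X$, then
\[
\sum_{\substack{\x\in\cP_X^6\\F(\x)=0}}W(\x)=\mu(W)q^{3X+5}+\sum_{L\in\Upsilon}\sum_{\x\in L\cap\cP_X^6}W(\x)+O_q(q^{(3-\delta)X}).
\]
\end{theorem}

This is the formula predicted by Hooley and by Manin--Peyre. It is proved in \cite[Theorem~1.3]{BGW2} under the Ratios Conjecture, for particular weights at infinity and with error $o(q^{3X})$. The upper bound $O_{q,\eps}(q^{(3+\eps)X})$ is \cite[Theorem~1.1]{GH}.

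We do not prove the Ratios Conjecture, and the circle method enters only through \cite{GH}, which we use to discard solutions with a vanishing subsum. Instead we bound cohomology in terms of a singular locus, in the manner of Hooley and Katz \cite{Hooley}, and take $q$ large enough to absorb the Betti numbers. This strategy is familiar from work of Sawin \cite{Sawin1,Sawin3}. Das, Lehmann, Tanimoto and Tosteson \cite{DLTT} have used a different cohomological method to study Manin's conjecture for quartic del Pezzo surfaces.

The obstacle is that the space of solutions is singular in bounded codimension, both along the spaces in $\Upsilon$ and where the $x_i$ have a common factor. We avoid the first locus by prescribing $\x$ at an auxiliary point. This destroys homogeneity in $\x$, but we can use the scaling of $t$ instead, as in \cite{Sawin2}. To handle the second locus we place the equation in the family
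\[
F(\x)=s\,(h^3m_0+h^2x_6m_1+hx_6^2m_2),
\]
where $s$ is fixed and $h$ has small degree. For $h\ne0$ this is a congruence to a small modulus, and these fibres supply the main term. The right hand side is chosen so that, near a typical common zero of the $x_i$, only the residue of $h$ modulo a small factor of $x_6$ matters. A Lefschetz argument then compares $h=0$ with $h\ne0$.

Throughout, $\cha(\FF_q)>3$ and $q$ exceeds a suitable absolute constant. Implied constants are absolute unless a subscript indicates otherwise.

\section{Local densities}\label{SEC:local}

For a place $v$ of $\FF_q(t)$, let $\OK_v$ be the completed local ring, with uniformiser $\pi_v$ and Haar measure of mass $1$. Put $|v|=q^{\deg v}$ and $\OA=\prod_v\OK_v$, where $v=\infty$ is included. We embed $\cP_X$ in $\OA$ by sending $x$ to $t^{-X}x$ at infinity and to $x$ elsewhere. This amounts to viewing $\cP_X$ as the space of binary forms of degree $X$. In particular, $\cP_X$ is equidistributed modulo any effective divisor of degree at most $X+1$.

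\begin{definition}
Let $D$ be an effective divisor on $\PP^1_{\FF_q}$. A \emph{weight of level $D$} is a function $W\colon\OA^6\to[0,1]$ that depends only on $\x\bmod D$ and satisfies $W(u\x)=W(\x)$ for all $u\in\OA^\times$.
\end{definition}

Write $F_0(\y)=y_1^3+y_2^3+y_3^3$. In a residue field with $Q$ elements, the standard evaluation by Jacobi sums \cite[Chapter~8]{IR} gives
\begin{equation}\label{eq:jacobi}
\#\{F_0=\kappa\}=\begin{cases}Q^2+O(Q)&\text{if }\kappa\ne0,\\Q^2+O(Q^{3/2})&\text{if }\kappa=0,\end{cases}
\qquad\#\{F=0\}=Q^5+O(Q^3).
\end{equation}
For a locally constant function $f$ on $\OK_v^6$, let
\[
\mu_v(f)=\lim_{l\to\infty}|v|^l\int_{\OK_v^6}f(\x)\bm1_{\ord_vF(\x)\ge l}\,d\x.
\]
By Hensel's lemma, the contribution from $\ord_v\x=j$ is independent of $l$ once $l-3j$ is large. When $f=1$ and $l>3j$ it is $|v|^{-3j}(1+O(|v|^{-2}))$, while the $\x$ with $3\ord_v\x\ge l$ contribute at most $|v|^{-l}$. Hence the limit exists and defines a measure, with
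\begin{equation}\label{eq:mu}
\mu_v(1)=1+O(|v|^{-2}),\qquad\mu_v(\bm1_{\ord_v\x\ge e})\ll|v|^{-3e}.
\end{equation}
We put $\mu=\prod_v\mu_v$, a measure of total mass $O(1)$.

Next we construct functions of three variables under which $F_0$ is exactly equidistributed. At infinity we use many scales at once, an idea taken from \cite{Diaconu,Wang,BGW2}.

\begin{definition}\label{DEF:nu}
For a finite place $v$, let $|v|^2\rho_v(\kappa)$ be the number of non-zero $\z\bmod v$ with $F_0(\z)\equiv\kappa$, and set
\[
\nu_v(\y)=\frac{\bm1_{\ord_v\y=0}}{\rho_v(F_0(\y))}.
\]
At infinity, fix an integer $\beta\ge0$ and put $J=\lfloor\beta/3\rfloor+1$. Call $\z\in\OK_\infty^3$ \emph{admissible} if $z_a^3+z_b^3$ is a unit for all $a\ne b$. Let $q^2\rho^\sharp(\kappa)$ be the number of admissible $\z\bmod\pi_\infty$ with $F_0(\z)\equiv\kappa$. When $\ord_\infty\kappa=\beta$, put
\[
\rho_\infty(\kappa)=\sum_{0\le j<J}\rho^\sharp(\pi_\infty^{-3j}\kappa).
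\]
Set $\nu_\infty(\y)=1/\rho_\infty(F_0(\y))$ if $\ord_\infty F_0(\y)=\beta$ and $\pi_\infty^{-j}\y$ is admissible for some $0\le j<J$. Otherwise set $\nu_\infty(\y)=0$.
\end{definition}

Only $O(q)$ solutions of $F_0(\z)=\kappa$ in $\FF_q^3$ are inadmissible. Thus \eqref{eq:jacobi} gives
\begin{equation}\label{eq:rho}
\rho_v=1+O(|v|^{-1/2})\quad(v\ne\infty),\qquad\rho_\infty=J(1+O(q^{-1/2})),
\end{equation}
so the definition makes sense. Each $\nu_v$ is invariant under scaling by $\OK_v^\times$, under permutations, and under multiplying a coordinate by a cube root of unity. It depends only on $\y\bmod\pi_v$ if $v$ is finite, and only on $\y\bmod\pi_\infty^{\beta+1}$ if $v=\infty$.

\begin{lemma}\label{LEM:nu}
Let $\nu_v\otimes\nu_v$ denote the function $\nu_v(x_1,x_2,x_3)\nu_v(x_4,x_5,x_6)$. For finite $v$ we have
\[
\mu_v(\nu_v\otimes\nu_v)=\int\nu_v=1,\qquad\int\nu_v^2=1+O(|v|^{-2}).
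\]
At infinity we have
\[
\mu_\infty(\nu_\infty\otimes\nu_\infty)=\int\nu_\infty=(q-1)q^{-\beta-1},\qquad\int\nu_\infty^2=\frac{1+O(q^{-1/2})}{J}\int\nu_\infty.
\]
\end{lemma}

\begin{proof}
Let $U_v=\OK_v$ for finite $v$, and let $U_\infty=\pi_\infty^\beta\OK_\infty^\times$. By Hensel's lemma, $F_0$ pushes Haar measure on $\supp\nu_v$ forward to $\rho_v(\kappa)\,d\kappa$ on $U_v$. It therefore pushes $\nu_v(\y)\,d\y$ forward to Haar measure on $U_v$. Since $U_v=-U_v$ is open and compact, both $\int\nu_v$ and $\mu_v(\nu_v\otimes\nu_v)$ equal its volume.

Similarly $\int\nu_v^2=\int_{U_v}\rho_v^{-1}$. At infinity we apply \eqref{eq:rho}. At a finite place we use $\rho_v^{-1}=2-\rho_v+O((\rho_v-1)^2)$. Here $\int\rho_v=1-|v|^{-3}$, and $\int(\rho_v-1)^2\ll|v|^{-2}$ by \eqref{eq:jacobi}.
\end{proof}

\section{Variance analysis}

In this section we deduce Theorem~\ref{THM:main} from Theorem~\ref{THM:count}, which is proved in \S\S~\ref{SEC:free}--\ref{SEC:final}. The second moment method is that of \cite{Diaconu,Wang,BGW2}. The better rate comes from having divided by the local densities in advance.

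\begin{proof}[Proof of Theorem~\ref{THM:main}]
Take $\delta_0=\delta/20$ and let $\frac23\le A\le\delta_0B$. In what follows $B\to\infty$ with $q$ fixed, and all estimates are uniform in $A$. Put
\[
X=\lfloor B/3+A\rfloor,\qquad\beta=3X-B.
\]
Then $0\le\beta\le3A\le\frac9{20}\delta X$, and
\begin{equation}\label{eq:J}
J=X-\lceil B/3\rceil+1\ge\lfloor A+\tfrac13\rfloor\ge\tfrac35A.
\end{equation}
Let $M_0$ be the largest integer with $q^{M_0}\le\delta X/4$. Define $\nu=\nu_\infty\prod_v\nu_v$, the product being over finite places of degree at most $M_0$. This function is periodic modulo a divisor of degree at most $\beta+1+2q^{M_0}\le\delta X$. By \eqref{eq:rho} we have $\sup\nu\le\exp(O(\sqrt X))$.

The function
\[
r(k)=\sum_{\substack{\y\in\cP_X^3\\F_0(\y)=k}}\nu(\y)
\]
is supported on the elements of $S_A$ of degree $B$. Let $n_B=(q-1)q^B$ be the number of polynomials of degree $B$. Equidistribution and Lemma~\ref{LEM:nu} give
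\begin{equation}\label{eq:first}
\sum_kr(k)=q^{3X+3}\int\nu=q^2n_B,\qquad\sum_{\y\in\cP_X^3}\nu(\y)^2=(1+O(q^{-1/2}))\frac{q^2n_B}{J}.
\end{equation}

Since $\nu$ is even, $\sum_kr(k)^2$ is the sum of $\nu\otimes\nu$ over the zeros of $F$ in $\cP_X^6$. We apply Theorem~\ref{THM:count} to $(\nu\otimes\nu)/\sup\nu^2$. The error term contributes $o(n_B/X)$. By Lemma~\ref{LEM:nu} and \eqref{eq:mu}, the main term is
\[
q^4n_B\prod_{\deg v>M_0}\mu_v(1)=q^4n_B\left(1+O(q^{-M_0}/M_0)\right)=q^4n_B+o(n_B/X).
\]
A space $L\in\Upsilon$ that pairs two of $x_1,x_2,x_3$ contributes nothing, by admissibility. There are at most $3!\cdot3^3=162$ other spaces, and each contributes $\sum_{\y}\nu(\y)^2$. Hence \eqref{eq:first} yields
\[
\sum_{\deg k=B}(r(k)-q^2)^2\le(162+O(q^{-1/2}))\frac{q^2n_B}{J}+o\left(\frac{n_B}{X}\right).
\]
Every $k\notin S_A$ contributes $q^4$ on the left. By \eqref{eq:J}, the proportion of such $k$ is at most $(270+O(q^{-1/2}))/(q^2A)+o(1/X)$. Since $A\le X$, this is at most $300/(q^2A)$ for large $q$ and $B$.
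\end{proof}

\section{Non-free solutions}\label{SEC:free}

In this section and the next we work over $\kk=\overline{\FF}_q$, and $\cP_X$ has coefficients in $\kk$. Zeros of forms are taken on $\PP^1$. Put
\[
\Pi(\x)=\prod_{\emptyset\ne I\subsetneq\{1,\dots,6\}}\ \sum_{i\in I}x_i^3.
\]
A \emph{solution} of degree $X$ is an $\x\in\cP_X^6$ with $F(\x)=0$. It is \emph{non-degenerate} if $\Pi(\x)\ne0$, and \emph{primitive} if the $x_i$ have no common zero. Write $\x^2=(x_1^2,\dots,x_6^2)$. To a primitive solution we attach the vector bundles
\[
\widehat T_{\x}=\ker\left(\sO(X)^6\to\sO(3X),\ \z\mapsto\x^2\cdot\z\right),\qquad T_{\x}=\widehat T_{\x}/\sO\x
\]
on $\PP^1$. Both have degree $3X$. We call $\x$ \emph{$n$-free} if $H^1(T_{\x}(-n))=0$; it is then $n'$-free for every $n'\le n$.

We need the solutions that are not free to have codimension linear in $X$. Bounds of this kind are known for hypersurfaces in many variables \cite{BS} and, away from accumulating families, in characteristic $0$ \cite{LRT}. Here the constants have to be independent of the characteristic.

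\begin{proposition}\label{PROP:free}
Let $X,n\ge0$. The primitive non-degenerate solutions of degree $X$ that are not $n$-free form a set of dimension at most $\frac{47}{16}X+O(n+1)$.
\end{proposition}

We may assume that $n<X$. If $\x$ is such a solution, then $T_{\x}$ has a line bundle quotient of degree at most $n$. Let $\mathcal K\subset\widehat T_{\x}$ be the kernel of the induced surjection. Then
\[
\sO(X)^6/\mathcal K\cong\sO(X+Z)\oplus\sO(X+Z'),\qquad0\le Z\le Z',\quad Z+Z'\le X+n.
\]
The quotient map is given by vectors $\bm c\in\cP_Z^6$ and $\bm d\in\cP_{Z'}^6$ that are independent at every point. Since $\sO\x\subset\mathcal K\subset\widehat T_{\x}$, we have
\begin{equation}\label{eq:cd}
\bm c\cdot\x=\bm d\cdot\x=0,\qquad\x^2=a\bm c+b\bm d,
\end{equation}
with $a\in\cP_{2X-Z}$ and $b\in\cP_{2X-Z'}$. The forms $a,b$ have positive degrees and no common zero, so neither vanishes identically. Note also that $Z<X$.

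We fix $Z$ and $Z'$, and bound the set of corresponding $\x$ in three ways. Observe that once four coordinates of a non-degenerate solution are given, the other two vary in dimension at most $2$. Indeed, the three linear factors of $x_i^3+x_j^3$ then divide a given non-zero form.

\begin{lemma}\label{LEM:small}
The solutions attached to $(Z,Z')$ form a set of dimension at most $\frac52X+7Z+O(n+1)$.
\end{lemma}

\begin{proof}
As $\bm c\cdot\x=0$ and no $x_i$ vanishes, we may assume that $c_1c_2\ne0$. Choose an effective divisor $R\le\dv b$ of degree $X-n$. Then $a$ is a unit modulo $R$, and $x_i^2\equiv ac_i\bmod R$ for all $i$. Put $\kappa=\deg\lfloor R/2\rfloor\le X/2$. For given $\kappa$, the divisor $R$ has at most $X-\kappa$ distinct points. So $(\bm c,R,a\bmod R)$ varies in dimension at most $6Z+6+2X-\kappa$.

The square roots of an element $y\in\kk[t]/(t^e)$ form a set of dimension at most $\min(\lfloor e/2\rfloor,\frac12\ord y)$. Therefore $x_1$ and $x_2$ each add at most $Z/2+n+1$ to the dimension, while $x_3$ and $x_4$ each add at most $\kappa+n+1$. The total is at most $2X+\kappa+7Z+O(n+1)$.
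\end{proof}

The other two bounds involve the dual form
\[
F^*(\bm e)=\prod\left(e_1^{3/2}\pm e_2^{3/2}\pm\dots\pm e_6^{3/2}\right),
\]
which has degree $48$. If $\z$ is a non-degenerate zero of $F$ over a field containing $\kk$, then exactly one factor vanishes at $\z^2$, and $\nabla F^*(\z^2)$ is a non-zero multiple of $\z$. Write $F^*(\x^2+\lambda\bm c)=\sum_jG_j\lambda^j$, and let $e\le\infty$ be the least $j$ with $G_j\ne0$. With $\theta_i=c_i/x_i^2$, the relevant factor is
\begin{equation}\label{eq:branch}
\sum_{j\ge0}\binom{3/2}{j}\lambda^j\sum_{i=1}^6x_i^3\theta_i^j.
\end{equation}
Thus $e$ is the order of this series, and $e\ge2$ by \eqref{eq:cd}.

\begin{lemma}\label{LEM:high}
The solutions with $e\ge5$ form a set of dimension at most $\frac{14}5X+O(n+1)$.
\end{lemma}

\begin{proof}
The first five binomial coefficients in \eqref{eq:branch} are $1,\frac32,\frac38,-\frac1{16},\frac3{128}$. They are non-zero in $\kk$, so $\sum_ix_i^3\theta_i^j=0$ for $0\le j\le4$. The $\theta_i$ are not all equal, since $b\ne0$. If they took at most five values, Vandermonde's determinant would give a vanishing proper subsum of $F(\x)$. Hence they are distinct, and solving the five equations shows that $x_i^3\prod_{j\ne i}(\theta_i-\theta_j)$ is independent of $i$.

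Put $p_{ij}=c_id_j-c_jd_i$. By \eqref{eq:cd} we have $\theta_i-\theta_j=bp_{ij}/(x_ix_j)^2$, whence
\[
\prod_{j\ne i}p_{ij}=\omega x_i^5\qquad(1\le i\le6)
\]
for some $\omega\ne0$ independent of $i$. As $\x$ is primitive, $\omega$ is a form of degree at most $5n$. At a zero of $x_i$ some $p_{ij}$ vanishes, and hence so does $\omega x_j^5$. So, with at most $5n$ exceptions, each zero of $x_1\cdots x_6$ is shared by $m\ge2$ coordinates.

A random set of four coordinates meets $m\ge2$ given ones with probability at most $\frac7{15}m$. The sum of $m$ over all zeros is at most $6X$. Hence some four coordinates have at most $\frac{14}5X+5n$ distinct zeros between them, and the lemma follows.
\end{proof}

\begin{lemma}\label{LEM:low}
The solutions with $e\le4$ form a set of dimension at most $3X-Z+O(n+1)$.
\end{lemma}

\begin{proof}
Let $\mathcal I$ be the constructible set of $(\x,\bm e)\in\cP_X^6\times\cP_{Z'+1}^6$, with $\x$ primitive, for which there is a reduced divisor $R$ of degree $2X-Z+1$ such that
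\begin{equation}\label{eq:I}
\ord_\tau F^*(\bm e)\in\{2,3,4\},\qquad\nabla F^*(\bm e(\tau))\in\kk^\times\x(\tau)\qquad(\tau\in R).
\end{equation}
Given $\x$ as in the lemma and $(f,l)\in\cP_{Z'-Z+1}\times\cP_1$, put $\bm e=f\bm c+l\bm d$ and $r=fb-la$. Then
\[
b\bm e=l\x^2+r\bm c,\qquad b^{48}F^*(\bm e)=\sum_{j\ge e}G_jl^{48-j}r^j.
\]
At every point, the linear system of forms $r$ has members of order $0$ and of order $1$. So for generic $(f,l)$ the zeros of $r$ are simple and avoid those of $lbG_e\Pi(\x)$. Then \eqref{eq:I} holds with $R=\dv r$. The fibre of $\mathcal I$ over $\x$ thus has dimension at least $Z'-Z$. Since $3Z'+2Z\le3X-Z+3n$, it suffices to prove that
\begin{equation}\label{eq:dimI}
\dim\mathcal I\le4Z'+Z+O(n+1).
\end{equation}

We project to $\bm e$. For primitive $\x$, write $\sO(X)^6/\sO\x\cong\bigoplus_{i=1}^5\sO(X+n_i)$, where $n_i\ge0$ and $\sum n_i=X$. Given $\bm e$, there are finitely many choices of $R$. Any two $\x$ belonging to the same $R$ are proportional along $R$. So each fibre has dimension at most the largest possible value of
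\[
1+h^0\Big(\bigoplus_i\sO(X+n_i)(-R)\Big)=1+\sum_i\max(0,n_i-X+Z),
\]
which is at most $Z+1$.

Now take a smooth locally closed subset $\mathcal D$ of the image, of full dimension, on which the number of distinct zeros of $F^*(\bm e)$ is constant. Fix a point of $\mathcal D$, with corresponding $\x$ and $R$, and choose the coordinate $t$ so that none of the zeros is at infinity. On an \'etale neighbourhood in $\mathcal D$, Hensel's lemma splits $F^*(\bm e)$ into a unit and coprime monic factors, one for each zero. Each factor must continue to have a single zero. The factor at $\tau\in R$ has degree $2$, $3$ or $4$, which is invertible in $\kk$. It is therefore the corresponding power of $t-\tilde\tau$, for a regular function $\tilde\tau$.

On differentiating, we see that every tangent vector $\dot{\bm e}$ to $\mathcal D$ satisfies $\nabla F^*(\bm e(\tau))\cdot\dot{\bm e}(\tau)=0$. By \eqref{eq:I}, the form $\x\cdot\dot{\bm e}\in\cP_{X+Z'+1}$ vanishes on $R$, and so lies in a space of dimension at most $n+1$. The $\dot{\bm e}$ with $\x\cdot\dot{\bm e}=0$ are the sections of $\bigoplus_i\sO(Z'+1-n_i)$. These form a space of dimension
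\[
\sum_i\max(0,Z'+2-n_i)\le5(Z'+2)-X+\max(0,X-Z'-2)\le4Z'+n+10.
\]
This proves \eqref{eq:dimI}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PROP:free}]
Use Lemma~\ref{LEM:small} if $Z\le X/16$, and Lemmas~\ref{LEM:high} and~\ref{LEM:low} otherwise.
\end{proof}

\begin{lemma}\label{LEM:dim}
Let $R$ be an effective divisor of degree at most $n$. The primitive $n$-free solutions of degree $X$ with $x_6\equiv0\bmod R$ form a set of dimension at most $3X+5-\deg R$. Moreover, the set of all primitive non-degenerate solutions of degree $X$ has dimension at most $3X+O(1)$.
\end{lemma}

\begin{proof}
In the first case, tangent vectors are sections of the kernel of the map $\widehat T_{\x}\to\sO(X)|_R$ given by the sixth coordinate. This map is surjective, because at a zero of $x_6$ some other $x_i$ is non-zero. Its kernel contains $\sO\x+\widehat T_{\x}(-R)$ with finite colength. The latter is an extension of $T_{\x}(-R)$ by $\sO$, so the kernel has no $H^1$ and Riemann--Roch gives the bound. For the second statement, take $n=0$ and apply Proposition~\ref{PROP:free}.
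\end{proof}

\section{Cohomological results}

Fix a prime $\ell\ne\cha(\kk)$. Let $\cC=Rj_*\Ql$, where $j\colon\Gm\to\Aff^1$ is the inclusion. Its cohomology sheaves are $\Ql$ in degree $0$ and the skyscraper $\Ql(-1)$ at the origin in degree $1$. We begin with a form of the weak Lefschetz theorem.

\begin{definition}
Let $\Omega\subset\Aff^N$ be locally closed and let $\xi$ be a coordinate function. We say that $\Omega$ \emph{splits} at $y\in\Aff^N$ if there are smooth morphisms
\[
\mathcal U\to\Aff^N\qquad\text{and}\qquad(\Theta,\xi)\colon\mathcal U\to\mathcal Z\times\Aff^1,
\]
the first having $y$ in its image, such that the preimage of $\Omega$ in $\mathcal U$ is a union of fibres of $\Theta$. Let $\Sigma$ be the set of points at which $\Omega$ does not split. It is a closed subset of $\overline\Omega$.
\end{definition}

\begin{lemma}\label{LEM:lefschetz}
Suppose that $\Gm$ acts diagonally on $\Aff^N$ with positive weights and preserves $\Omega$. Then $H^i_c(\Omega,\xi^*\cC)=0$ for $i>\dim\Omega+\dim\Sigma+1$.
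\end{lemma}

\begin{proof}
Let $\mathcal N$ be the constant sheaf on $\Omega$, extended by zero, and let $\iota$ be the inclusion of $\{\xi\ne0\}$ in $\Aff^N$. Adjunction gives a distinguished triangle
\[
\mathcal N\otimes\xi^*\cC\longrightarrow R\iota_*\iota^*\mathcal N\longrightarrow\mathcal Q.
\]
The contraction principle (see \cite{Springer} or \cite[Lemma~6]{Braden}) states that the compactly supported cohomology of a $\Gm$-equivariant constructible complex on $\Aff^N$ equals its costalk at the origin. The costalk of $R\iota_*\iota^*\mathcal N$ vanishes, because $\xi(0)=0$. Hence $H^i_c(\Omega,\xi^*\cC)\cong H_c^{i-1}(\Aff^N,\mathcal Q)$.

Suppose that $\Omega$ splits at $y$. Since $\Theta$ is open, the preimage of $\Omega$ is $\Theta^{-1}(\Omega')$ for a locally closed $\Omega'\subset\mathcal Z$. For $\Omega'\times\Aff^1$, the first arrow of the triangle is an isomorphism by the K\"unneth formula \cite[Th.~finitude and its appendix]{SGA}. By smooth base change, $\mathcal Q$ vanishes at $y$. So $\mathcal Q$ is supported on $\Sigma$.

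As $\iota$ is affine, Artin's theorem \cite[Th\'eor\`eme~4.1.1]{BBD} gives $\dim\supp R^a\iota_*\iota^*\mathcal N\le\dim\Omega-a$. The first term of the triangle lies in degrees $0$ and $1$, with support in $\overline\Omega$. Therefore
\[
\dim\supp\mathcal H^a(\mathcal Q)\le\min(\dim\Omega-a,\dim\Sigma)
\]
for all $a$. It follows that $H^b_c(\Aff^N,\mathcal H^a(\mathcal Q))=0$ when $a+b>\dim\Omega+\dim\Sigma$, as required.
\end{proof}

We now describe the varieties to which this will be applied. Let $\eta\le\frac1{20}$ be a small positive absolute constant, to be fixed below, and let $0\le\sigma<H\le\eta X$ be integers. Put
\[
\Psi=h^3m_0+h^2x_6m_1+hx_6^2m_2,\qquad h\in\cP_H,\quad m_j\in\cP_{(3-j)(X-H)-\sigma-1}.
\]
Let $M$ be the dimension of the space of triples $\m=(m_0,m_1,m_2)$, and let $\xi$ be the coefficient of $t^H$ in $h$.

Fix a non-degenerate zero $\bm b\in\kk^6$ of $F$ and a monic $s\in\kk[t]$ of degree $\sigma$. Fix also a locally closed set $\mathcal R$ of pairs $(\x,h)\bmod s$ that is stable under $(\x,h)\mapsto(u\x,u'h)$, for all units $u,u'$ modulo $s$. Define
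\begin{equation}\label{eq:Omega1}
\Omega_1=\left\{(\x,h,\m):\ \x\in\bm bt^X+\cP_{X-1}^6,\ F(\x)=s\Psi,\ (\x,h)\bmod s\in\mathcal R\right\}.
\end{equation}

\begin{proposition}\label{PROP:vanish}
We have $H^i_c(\Omega_1,\xi^*\cC)=0$ unless $i\le2M+6X-\frac13H+O(\sigma+1)$.
\end{proposition}

To obtain a torus action we add a variable $\lambda$. Write $s=\prod_i(t-\vartheta_i)$ and $s_\lambda=\prod_i(t-\lambda\vartheta_i)$. Let $\Aff^N$ be the space of all $(\lambda,\x,h,\m)$ with $\x\in\bm bt^X+\cP_{X-1}^6$, and let $\Omega\subset\Aff^N$ be given by
\[
\lambda\ne0,\qquad F(\x)=s_\lambda\Psi,\qquad(\x(\lambda t),h(\lambda t))\bmod s\in\mathcal R.
\]
For $f\in\cP_n$ put $f^\alpha=\alpha^nf(t/\alpha)$. The two commuting actions
\[
(\lambda,\x,h,\m)\mapsto(\alpha\lambda,\x^\alpha,h^\alpha,\alpha\m^\alpha),\qquad(h,m_j)\mapsto(\alpha_1h,\alpha_1^{j-3}m_j)
\]
preserve $\Omega$. The first fixes $\xi$ and identifies $\Omega$ with $\Gm\times\Omega_1$. On combining them with $\alpha=\alpha_1^4$, we obtain an action on $\Aff^N$ with positive weights.

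The next lemma is the heart of the proof. Its use of a Weierstrass factor of one coordinate is modelled on Drinfeld's proof of the Grinberg--Kazhdan theorem \cite{Drinfeld}.

\begin{lemma}\label{LEM:split}
Let $y=(\lambda^0,\x^0,h^0,\bm0)\in\Aff^N$. Suppose that $\x^0=g\y$, where $g$ is monic of degree $G\le2H$ and $\y$ is a primitive $20H$-free solution. If $h^0\ne0$, or if $\deg\gcd(x^0_6,g^3)\le H-\sigma$, then $\Omega$ splits at $y$.
\end{lemma}

\begin{proof}
Let $\tau$ run over the roots of $gs_{\lambda^0}$. Put $s_\tau=\prod_{\lambda^0\vartheta_i=\tau}(t-\lambda\vartheta_i)$, so that $s_\lambda=\prod_\tau s_\tau$. If $\ord_\tau x_6^0\le3\ord_\tau g$, we say that $\tau$ has type~I and put $i(\tau)=6$. Otherwise $\tau$ has type~II, and we choose $i(\tau)\ne6$ with $\ord_\tau x^0_{i(\tau)}=\ord_\tau g$.

\smallskip\noindent\emph{The cover.}
A point of $\mathcal U$ is a point of $\Aff^N$ together with the following data for each $\tau$:
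\begin{itemize}
\item a factorisation $x_{i(\tau)}=\gamma_\tau x'_\tau$ into coprime factors, with $\gamma_\tau$ monic of degree $\ord_\tau x^0_{i(\tau)}$;
\item units $u_\tau,u'_\tau$ modulo $\Delta_\tau=s_\tau\gamma_\tau^3$.
\end{itemize}
We require the $\Delta_\tau$ to be pairwise coprime, and we represent residue classes by their remainders. Coprime factorisations deform uniquely, so $\mathcal U\to\Aff^N$ is smooth. Let $\tilde y$ be the point above $y$ at which each $\gamma_\tau$ is a power of $t-\tau$ and $u_\tau=u'_\tau=1$.

Put $\Gamma_\tau=s_\tau\gamma_\tau$ in type~I and $\Gamma_\tau=\Delta_\tau$ in type~II. Let $\Delta=\prod_\tau\Delta_\tau$ and $\Gamma=\prod_\tau\Gamma_\tau$. At $\tilde y$ we have
\begin{equation}\label{eq:degrees}
g\mid\Delta,\qquad\deg\Delta\le\sigma+9G<19H,\qquad\Gamma=s_{\lambda^0}\gcd(x_6^0,g^3).
\end{equation}

\smallskip\noindent\emph{The map $\Theta$.}
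For each $\tau$ define
\[
w_\tau=u_\tau x'_\tau\bmod s_\tau,\qquad z_{\tau,i}=u_\tau x_i\bmod\Delta_\tau\quad(i\ne i(\tau)),\qquad h_\tau=u'_\tau h\bmod\Gamma_\tau.
\]
Complete the vector $\z_\tau$ by $z_{\tau,i(\tau)}=\gamma_\tau w_\tau$. Then
\begin{equation}\label{eq:z}
u_\tau\x\equiv\z_\tau\bmod s_\tau,\qquad u_\tau^3F(\x)\equiv F(\z_\tau)\bmod\Delta_\tau.
\end{equation}
Put $\omega_\tau=\gamma_\tau$ in type~I and $\omega_\tau=z_{\tau,6}$ in type~II. We claim that
\begin{equation}\label{eq:m}
u_\tau^3(s_\lambda/s_\tau)\Psi\equiv h_\tau^3m_{\tau,0}+h_\tau^2\omega_\tau m_{\tau,1}+h_\tau\omega_\tau^2m_{\tau,2}\bmod\gamma_\tau^3,
\end{equation}
where $\m_\tau=A_\tau\m\bmod\gamma_\tau^3$, for an invertible matrix $A_\tau$ that depends regularly on the variables other than $\m$. In type~II this is clear, with $A_\tau$ diagonal. In type~I, write $u'_\tau h=h_\tau+\gamma_\tau h'$. Modulo $\gamma_\tau^3$ we then have
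\begin{align*}
(u'_\tau h)^3&\equiv h_\tau^3+3h'\,h_\tau^2\gamma_\tau+3(h')^2\,h_\tau\gamma_\tau^2,\\
(u'_\tau h)^2x_6&\equiv x'_\tau\,(h_\tau^2\gamma_\tau+2h'\,h_\tau\gamma_\tau^2),\\
(u'_\tau h)x_6^2&\equiv(x'_\tau)^2\,h_\tau\gamma_\tau^2.
\end{align*}
So we can take $A_\tau$ triangular, with units on the diagonal.

Let $Q$ be the quotient of $F(\x)-s_\lambda\Psi\in\cP_{3X-1}$ on division by $\Delta$. Define $\Theta$ to be the map to affine space that records the coefficients of
\[
\lambda,\qquad Q,\qquad\big(\gamma_\tau,\ w_\tau,\ (z_{\tau,i})_{i\ne i(\tau)},\ h_\tau,\ \m_\tau\big)_\tau.
\]
The equation $F(\x)=s_\lambda\Psi$ holds if and only if $Q=0$ and it holds modulo every $\Delta_\tau$. By \eqref{eq:z} and \eqref{eq:m}, this is decided by $\Theta$. The map $\Theta$ also determines $\lambda$, and it determines $\x$ and $h$ modulo $s_\lambda$ up to units. Hence the preimage of $\Omega$ is a union of fibres of $\Theta$.

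\smallskip\noindent\emph{Smoothness.}
Since we may shrink $\mathcal U$, it remains to show that the differential of $(\Theta,\xi)$ at $\tilde y$ is surjective. Because $\m=\bm0$ at $\tilde y$, it is block triangular, with diagonal blocks
\[
\dot\lambda\mapsto\dot\lambda,\qquad\dot\m\mapsto(\dot\m_\tau),\qquad(\dot\x,\dot u_\tau)\mapsto(\dot\gamma_\tau,\dot w_\tau,\dot z_{\tau,i},\dot Q),\qquad(\dot h,\dot u'_\tau)\mapsto(\dot h_\tau,\dot\xi).
\]
The second block is surjective, since $\prod_\tau\gamma_\tau^3$ has degree at most $18H\le X-H-\sigma$. In the fourth block we have $\dot h_\tau=\dot h+\dot u'_\tau h^0\bmod\Gamma_\tau$. So we need only be able to prescribe both $\dot h\bmod\gcd(h^0,\Gamma)$ and the coefficient of $t^H$ in $\dot h$. This is possible if $\deg\gcd(h^0,\Gamma)\le H$, which holds under either hypothesis of the lemma, by \eqref{eq:degrees}.

We turn to the third block. As $\deg\Delta\le X$, we may choose $\dot\x\bmod\Delta$ freely, and this gives all values of $(\dot\gamma_\tau,\dot w_\tau,\dot z_{\tau,i})$. It remains to obtain every $\dot Q$ while these vanish. Let $\Lambda_\tau\subset\sO_\tau^6$ consist of the vectors whose $i(\tau)$th coordinate is divisible by $s_\tau\gamma_\tau$ and whose other coordinates are divisible by $\Delta_\tau$. If $\dot\x+\dot u_\tau\x^0\in\Lambda_\tau$ for all $\tau$, then
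\[
\dot\gamma_\tau=\dot w_\tau=\dot z_{\tau,i}=0,\qquad\dot Q=3(\x^0)^2\cdot\dot\x/\Delta.
\]

Let $\mathcal S\subset\sO(X)^6$ be the sheaf of sections that lie in $\sO_\tau\x^0+\Lambda_\tau$ at each $\tau$ and take a value in $\kk\bm b$ at infinity. Let $E$ be the sum of $\infty$ and the divisor of zeros of $\Delta$. Since $(\x^0)^2\cdot\Lambda_\tau=\Delta_\tau\sO_\tau$ and $F(\x^0)=0$, pairing with $(\x^0)^2$ gives a surjection
\[
\mathcal S\longrightarrow\sO(3X)(-E).
\]
Its kernel contains $\sO\x^0+\widehat T_{\y}(G)(-E)$ with finite colength. As $g\mid\Delta$, this subsheaf is an extension of $T_{\y}(G)(-E)$ by $\sO$. It has no $H^1$, because $\y$ is $20H$-free. Hence the map is surjective on global sections. On subtracting a constant multiple of $\x^0$, which lies in the kernel, we may take each preimage in $\cP_{X-1}^6$. Thus every $\dot Q$ occurs.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PROP:vanish}]
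The closed sets $\overline\Omega$ and $\Sigma$ are stable under $\Gm$, so each of their components contains the origin. Their dimensions therefore drop by at most $M$ on setting $\m=\bm0$. When $\m=\bm0$ we have $F(\x)=0$. Write $\x=g\y$, with $g$ monic of degree $G$ and $\y$ primitive of degree $X-G$. Then $\y$ is non-degenerate, since $\bm b$ is. By Lemma~\ref{LEM:dim}, the $\x$ with a given $G$ vary in dimension at most $3X-2G+O(1)$. In particular
\[
\dim\Omega\le M+3X+H+O(1).
\]

By Lemma~\ref{LEM:split}, the points of $\Sigma$ with $\m=\bm0$ fall into three classes.
\begin{enumerate}
\item Those with $G>2H$. They vary in dimension at most $3X-3H+O(1)$.
\item Those for which $G\le2H$ and $\y$ is not $20H$-free. By Proposition~\ref{PROP:free} they vary in dimension at most $\frac{47}{16}X+O(H)$. We fix $\eta$ so that this is at most $3X-2H$.
\item Those for which $G\le2H$, $\y$ is $20H$-free, $h=0$ and $G+G'>H-\sigma$, where $G'=\deg\gcd(y_6,g^2)$. Given $g$, there are finitely many choices for this gcd. So by Lemma~\ref{LEM:dim} these points vary in dimension at most $3X-2G-G'+O(1)$. Since $G'\le2G$, we have $2G+G'\ge\frac43(G+G')>\frac43(H-\sigma)$.
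\end{enumerate}
It follows that
\[
\dim\Sigma\le M+3X-\tfrac43H+O(\sigma+1).
\]
By the K\"unneth formula, $H^i_c(\Omega_1,\xi^*\cC)$ is a direct summand of $H_c^{i+2}(\Omega,\xi^*\cC)$. Lemma~\ref{LEM:lefschetz} completes the proof.
\end{proof}

\section{Main term and linear spaces}\label{SEC:final}

We return to $\FF_q$. Put $H=\lfloor\eta X\rfloor$, and write $N(W)$ for the left hand side in Theorem~\ref{THM:count}. We first treat a residue class that is non-degenerate at an auxiliary prime.

\begin{proposition}\label{PROP:class}
Let $\varpi\in\OK$ be a prime of degree $d$, occurring with multiplicity $1$ in an effective divisor $D'$ of degree at most $H$. Let $W$ be the indicator function of one $\OA^\times$-orbit of vectors modulo $D'$, and suppose that $\varpi\nmid\Pi(\x)$ on this orbit. Then, for an absolute constant $C$,
\[
N(W)=\mu(W)q^{3X+5}+O\left(C^Xq^{3X-H/6+O(\deg D')}\right).
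\]
\end{proposition}

We may assume that $\varpi\mid F(\x)$ on the orbit, since otherwise $N(W)=\mu(W)=0$. Put $\sigma=\deg D'-1$ and let $s\in\cP_{\sigma+1}$ have divisor $D'$. Let $\mathcal Y$ be the $\FF_q$-variety of $(\x,h,\m)$ such that $\x\in\cP_X^6$ lies in the orbit and $F(\x)=s\Psi$. Over $\kk$, the first condition says that at each point of $D'$ the residue of $\x$ generates a given cyclic module. So it consists of linear equations and at most $\deg D'$ linear inequations. We shall estimate
\[
\Xi=\sum_{(\x,h,\m)\in\mathcal Y(\FF_q)}\chi(h),\qquad\chi(h)=1-q^d\bm1_{\varpi\mid h},
\]
in two ways. The proposition follows on comparing the next two lemmas.

\begin{lemma}
We have $\Xi\ll C^Xq^{M+3X-H/6+O(\deg D')}$.
\end{lemma}

\begin{proof}
Consider the Weil restriction of $j\colon\Gm\to\Aff^1$ from $\OK/\varpi$ to $\FF_q$. Take the derived direct image of $\Ql$ along it, and let $\cC_\varpi$ be the pullback of this to $\mathcal Y$ under $h\bmod\varpi$. If $a_1,\dots,a_d$ are the roots of $\varpi$, then over $\kk$ we have
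\[
\cC_\varpi=\bigotimes_{i=1}^dh(a_i)^*\cC.
\]
At an $\FF_q$-point with $\varpi\nmid h$ the stalk is $\Ql$. If $\varpi\mid h$, it is the exterior algebra on $\Ql(-1)^d$, with Frobenius permuting the summands cyclically, so its trace is $1-q^d$. Thus $\cC_\varpi$ has trace function $\chi(h)$. Its cohomology sheaf in degree $a$ has weight $2a$ and vanishes for $a>d$. By Deligne's theorem \cite[\S~3.3]{Deligne}, the weights of $H^i_c(\mathcal Y_\kk,\cC_\varpi)$ are at most $i+d$.

For $I\subset\{1,\dots,d\}$, let $\mathcal Y_I\subset\mathcal Y_\kk$ be given by $h(a_i)=0$ for $i\in I$. Filtering all factors but the first, we see that $\cC_\varpi$ is an iterated extension of the complexes $h(a_1)^*\cC[-\#I]$ on $\mathcal Y_I$, with $1\notin I$. Move $a_1$ to infinity by an automorphism of $\PP^1_\kk$. The condition at that point becomes $\x\in\kk^\times\bm bt^X+\cP_{X-1}^6$, for a non-degenerate zero $\bm b$ of $F$. The form $s$ becomes a polynomial of degree $\sigma$, which we may take monic after rescaling $\m$. The action $(\x,m_j)\mapsto(\alpha\x,\alpha^{3-j}m_j)$ now identifies $\mathcal Y_I$ with $\Gm\times\Omega_1$, for a variety $\Omega_1$ of the form \eqref{eq:Omega1}, and $h(a_1)$ becomes a non-zero multiple of $\xi$. By Proposition~\ref{PROP:vanish}, we have $H^i_c(\mathcal Y_\kk,\cC_\varpi)=0$ unless
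\[
i\le2M+6X-\tfrac13H+O(\deg D').
\]

On adding a variable for each inequation, every $\mathcal Y_I$ becomes a closed subvariety of some $\Aff^n$ with $n\ll X$, defined by equations of degree at most $4$. The compactly supported Betti numbers of such a variety sum to at most $3\cdot108^n$, by Wan and Zhang \cite[Corollary~1.1.4]{WZ}. (An earlier bound of Katz \cite[Theorem~12]{Katz} would serve equally well.) Filtering all $d$ factors, we find that $H^*_c(\mathcal Y_\kk,\cC_\varpi)$ has dimension $O(C^X)$. The lemma now follows from the Grothendieck--Lefschetz trace formula.
\end{proof}

\begin{lemma}
We have
\[
\Xi=(q^d-1)q^M\left(\mu(W)q^{3X+5}-N(W)+O\big(q^{3X-H/3+O(\deg D')}\big)\right).
\]
\end{lemma}

\begin{proof}
The terms with $h=0$ contribute $(1-q^d)q^MN(W)$. Suppose that $h\ne0$. Since $m_1$ and $m_2$ run over all residues modulo $h^2$, the linear map $\m\mapsto s\Psi$ has as its image the forms in $\cP_{3X}$ that vanish on
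\[
E=D'+\dv h+2\min(\dv h,\dv x_6).
\]
So for given $\x$ the number of $\m$ is $q^{M-3X-1+\deg E}$ if $F(\x)\equiv0\bmod E$, and is zero otherwise. This depends only on $\x$ modulo $D'+3\dv h$, a divisor of degree at most $4H\le X$. Write $W=\prod_vW_v$ and $n_v=\ord_vD'$. By equidistribution, the fibre of $\mathcal Y(\FF_q)$ over $h$ has $q^{M+3X+5}\prod_vf_v(\ord_vh)$ points, where
\[
f_v(e)=\int_{\OK_v^6}W_v(\x)|v|^l\bm1_{\ord_vF(\x)\ge l}\,d\x,\qquad l=n_v+e+2\min(e,\ord_vx_6).
\]

We claim that for all $e\ge0$ we have
\begin{equation}\label{eq:fv}
f_v(e)=\mu_v(W_v)+O(|v|^{n_v-3e}),\qquad f_\varpi(e)=\mu_\varpi(W_\varpi).
\end{equation}
Consider $\x=\pi_v^j\y$, with $\ord_v\y=0$ and $j<e$. Fix $y_6$, and with it $l$. The condition is that $\ord_vF(\y)\ge l-3j$, where $l-3j\ge\max(1,n_v)$. This forces one of $y_1,\dots,y_5$ to be a unit. By Hensel's lemma, the integral over these five variables does not change if $l$ is increased. So such $\x$ contribute equally to $f_v(e)$ and to $\mu_v(W_v)$. The $\x$ with $\ord_v\x\ge e$ contribute $O(|v|^{n_v-3e})$ to both, trivially and by \eqref{eq:mu}. At $\varpi$ only $j=0$ occurs and $l\ge1=n_\varpi$, so the first argument applies for every $e$. This proves \eqref{eq:fv}.

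Put $f_v(-1)=0$. For an effective divisor $R$ let
\[
f'(R)=\prod_v\big(f_v(\ord_vR)-f_v(\ord_vR-1)\big),
\]
so that $\prod_vf_v(\ord_vh)=\sum_{R\le\dv h}f'(R)$. If $n_v=0$ then $f_v(0)=1$, and $f_v(e)-f_v(e-1)\ll|v|^{-3e/2}$ by \eqref{eq:mu} and \eqref{eq:fv}. If $n_v\ge1$, the difference is $O(|v|^{4n_v-3e})$. As $q$ is large, we obtain
\[
|f'(R)|\le q^{5\deg D'-\frac43\deg R}.
\]
Thus $\sum_Rf'(R)$ converges absolutely to $\mu(W)$, and the terms with $\deg R>H-d$ contribute $O(q^{-H/3+O(\deg D')})$ in absolute value.

By \eqref{eq:fv}, we have $f'(R)=0$ if $\varpi$ occurs in $R$. For any other $R$, consider the sum of $\chi(h)$ over the non-zero $h\in\cP_H$ that vanish on $R$. If $\deg R\le H-d$, then these $h$ together with $0$ are equidistributed modulo $\varpi$, and the sum is $-\chi(0)=q^d-1$. If $\deg R>H-d$, then none of them is divisible by $\varpi$, and the sum lies between $0$ and $q^d-1$. Summing against $f'(R)$ gives the lemma.
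\end{proof}

It remains to remove the auxiliary prime and to count the degenerate solutions.

\begin{proof}[Proof of Theorem~\ref{THM:count}]
We may assume that $X$ is large. Let $\eps_0>0$ be a small absolute constant, suppose that $\deg D\le\eps_0X$, and put $d=\lfloor\eps_0X\rfloor+1$. No prime $\varpi$ of degree $d$ occurs in $D$. The function $W^\varpi=W\bm1_{\varpi\nmid\Pi}$ is a combination, with coefficients in $[0,1]$, of at most $q^{12d}$ indicator functions of the type in Proposition~\ref{PROP:class}, with $D'=D+\varpi$. Hence
\[
N(W^\varpi)=\mu(W^\varpi)q^{3X+5}+O\left(C^Xq^{3X-\eta X/6+O(\eps_0X+1)}\right).
\]
We choose first $\eps_0\le\eta/12$, and then $q_0$, so that the error is $O_q(q^{(3-\eta/12)X})$. This is the essential use of the size of $q$.

The equations $F=\Pi=0$ have $O(q^{4d})$ solutions modulo $\varpi$, so $\mu(W^\varpi)=\mu(W)+O(q^{-d})$. Let $N^\circ(W)$ be the contribution of the non-degenerate solutions to $N(W)$. For each of these, $\Pi(\x)$ is a non-zero polynomial of degree $O(X)$. It is therefore divisible by a proportion $O(Xq^{-d})$ of the primes of degree $d$. The degenerate solutions are not counted by any $N(W^\varpi)$. Averaging over $\varpi$, we obtain
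\[
\big(1+O(Xq^{-d})\big)N^\circ(W)=\mu(W)q^{3X+5}+O_q(q^{(3-\eps_0)X}).
\]
Thus $N^\circ(W)=\mu(W)q^{3X+5}+O_q(q^{(3-\delta)X})$, with $\delta=\eps_0/2$.

For the degenerate solutions we use two estimates of Glas and Hochfilzer \cite[Theorems~1.1 and~1.2]{GH}. The form $F$ has $O_{q,\eps}(q^{(3+\eps)X})$ zeros in $\cP_X^6$. The form $x_1^3+\dots+x_4^3$ has $O_{q,\eps}(q^{(3/2+\eps)X})$ zeros in $\cP_X^4$, apart from the $O_q(q^{2X})$ in which the cubes cancel in pairs.

A degenerate solution has a vanishing subsum of length $1$, $2$ or $3$. In the first case there are $O_{q,\eps}(q^{(5/2+\eps)X})$ solutions, by Cauchy's inequality and the two estimates. In the second case the same bound holds for the solutions that lie on no $L\in\Upsilon$. In the third case there are $O_q(q^{2X})$ solutions, because the curve $F_0=0$ has genus $1$ and so has only constant points over $\FF_q(t)$. Finally, every point of every $L\in\Upsilon$ is a degenerate solution, and two distinct spaces share $O_q(q^{2X})$ points of $\cP_X^6$. This completes the proof.
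\end{proof}

\begin{thebibliography}{99}

\bibitem{BBD}
A. A. Beilinson, J. Bernstein and P. Deligne, Faisceaux pervers. {\em Ast\'erisque} {\bf100} (1982), 5--171.

\bibitem{Braden}
T. Braden, Hyperbolic localization of intersection cohomology. {\em Transform.\ Groups} {\bf8} (2003), 209--216.

\bibitem{BGW1}
T. Browning, J. Glas and V. Y. Wang, Sums of three cubes over a function field. {\em Forum Math.\ Sigma} {\bf14} (2026), e112. ({\tt arXiv:2402.07146})

\bibitem{BGW2}
T. Browning, J. Glas and V. Y. Wang, Optimal sums of three cubes in $\FF_q[t]$. {\em Math.\ Z.} {\bf310} (2025), Paper No.~65. ({\tt arXiv:2408.03668}; we refer to this version.)

\bibitem{BS}
T. Browning and W. Sawin, Free rational curves on low degree hypersurfaces and the circle method. {\em Algebra Number Theory} {\bf17} (2023), 719--748.

\bibitem{DLTT}
R. Das, B. Lehmann, S. Tanimoto and P. Tosteson, Homological stability and Manin's conjecture for rational curves on quartic del Pezzo surfaces. {\em Preprint}, 2025.

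\bibitem{SGA}
P. Deligne, {\em Cohomologie \'etale (SGA $4\frac12$)}. Lecture Notes in Math.\ {\bf569}, Springer-Verlag, 1977.

\bibitem{Deligne}
P. Deligne, La conjecture de Weil.\ II. {\em Publ.\ Math.\ IH\'ES} {\bf52} (1980), 137--252.

\bibitem{Diaconu}
S. Diaconu, {\em On admissible integers of cubic forms}. Senior thesis, Princeton University, 2019.

\bibitem{Drinfeld}
V. Drinfeld, On the Grinberg--Kazhdan formal arc theorem. {\em Preprint}, 2002. ({\tt arXiv:math/0203263})

\bibitem{GH}
J. Glas and L. Hochfilzer, On a question of Davenport and diagonal cubic forms over $\FF_q(t)$. ({\tt arXiv:2208.05422})

\bibitem{Hooley}
C. Hooley, On the number of points on a complete intersection over a finite field (with an appendix by N. M. Katz). {\em J.\ Number Theory} {\bf38} (1991), 338--358.

\bibitem{IR}
K. Ireland and M. Rosen, {\em A classical introduction to modern number theory}. 2nd ed., Springer-Verlag, 1990.

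\bibitem{Katz}
N. M. Katz, Sums of Betti numbers in arbitrary characteristic. {\em Finite Fields Appl.} {\bf7} (2001), 29--44.

\bibitem{LRT}
B. Lehmann, E. Riedl and S. Tanimoto, Non-free sections of Fano fibrations. ({\tt arXiv:2301.01695})

\bibitem{Sawin1}
W. Sawin, Square-root cancellation for sums of factorization functions over short intervals in function fields. {\em Duke Math.\ J.} {\bf170} (2021), 997--1026.

\bibitem{Sawin2}
W. Sawin, General multiple Dirichlet series from perverse sheaves. {\em J.\ Number Theory} {\bf262} (2024), 408--453.

\bibitem{Sawin3}
W. Sawin, The asymptotic in Waring's problem over function fields via a singular locus in the circle method. ({\tt arXiv:2412.14053})

\bibitem{Springer}
T. A. Springer, A purity result for fixed point varieties in flag manifolds. {\em J.\ Fac.\ Sci.\ Univ.\ Tokyo Sect.\ IA Math.} {\bf31} (1984), 271--282.

\bibitem{WZ}
D. Wan and D. Zhang, Betti number bounds for varieties and exponential sums. ({\tt arXiv:2501.12623})

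\bibitem{Wang}
V. Y. Wang, Sums of cubes and the Ratios Conjectures. ({\tt arXiv:2108.03398})

\end{thebibliography}
\end{document}
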